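\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{cite,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sharpp}{\(\#\mathsf{P}\)}
\newcommand{\NP}{\(\mathsf{NP}\)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Cat}{Cat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}

\title{Counting Point Set Triangulations is Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that counting the triangulations of $n$ points in general position in the plane is $\#\mathsf{P}$-complete, and that approximating their number within a factor of $2^{n^{1-\varepsilon}}$ is $\mathsf{NP}$-hard for every $\varepsilon>0$.
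\end{abstract}

\section{Introduction}

The triangulations of a convex polygon are counted by the Catalan numbers, and those of any simple polygon can be counted in polynomial time by dynamic programming. Much less is understood about the triangulations of a set of $n$ points in the plane. There are at most $30^n$ of them~\cite{ShaShe}, and some point sets have $\Omega(9.08^n)$~\cite{RutWet}. Alvarez and Seidel~\cite{AlvSei} showed how to count them in time $O(2^nn^2)$, and Marx and Miltzow~\cite{MarMil} improved this to $n^{O(\sqrt n)}$. The known approximations are coarse: a factor of $2^{o(n)}$ can be achieved in subexponential time~\cite{AlvBriRaySei}, and a factor of $2^{\eps n}$, for any fixed $\eps>0$, in quasi-polynomial time~\cite{KarLinSle}.

Hardness, on the other hand, has been proved only for inputs that constrain the triangulation by something more than its vertices. Alvarez et al.~\cite{AlvBriCurRay} proved a parameterized hardness result for triangulations whose edges must come from a given list. Eppstein~\cite{Epp} proved that counting the triangulations of a polygon with holes is \sharpp-complete, and asked about point sets. More recently, Chambers et al.~\cite{ChaOphSchSol} proved \sharpp-hardness when each point has a prescribed degree in each of the four cardinal directions. Such constraints keep the gadgets of a reduction apart. A point set offers nothing comparable, because every segment between two of its points appears in some triangulation.

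In this paper we answer Eppstein's question by removing the constraints altogether:

\begin{theorem}\label{thm:main}
Counting the triangulations of a given planar point set is \sharpp-complete, even for points in general position with integer coordinates of polynomial magnitude.
\end{theorem}

As in~\cite{Epp}, completeness is under Turing reductions. We also show that the weakness of the known approximations is unavoidable:

\begin{theorem}\label{thm:approx}
For every fixed $\eps>0$, it is \NP-hard to approximate the number of triangulations of $n$ points in general position within a factor of $2^{n^{1-\eps}}$.
\end{theorem}

By the algorithm of~\cite{KarLinSle}, the exponent $n^{1-\eps}$ cannot be raised to $\Omega(n)$ unless \NP{} has quasi-polynomial algorithms. The same construction gives point sets on which the random flip walk needs exponential time to mix (Corollary~\ref{cor:flip}).

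To prove Theorem~\ref{thm:main}, we first show that counting remains hard for polygons in which each vertex sees a bounded number of others. We then simulate the boundary of such a polygon using tiny convex chains of points, in two roles. A \emph{probe} is a chain of $k$ edges; extrapolating the number of triangulations to $k=-1$ forces one chosen edge to be present. This works only for probes that cannot see each other. We separate them by \emph{walls}, pairs of much longer chains that almost all triangulations connect to each other. The walls distort the count, but they can all be placed outside the polygon, where their effect factors out once the probes have forced its boundary.

Several ingredients come from earlier work. Our walls are versions of the double chain of Garc\'ia, Noy, and Tejel~\cite{GarNoyTej}, and they gain their weight in the same way as Eppstein's pairs of lenses~\cite{Epp}. Generating functions for nearly flat chains were developed in~\cite{HurNoy,BacMou,RutWet}; Lemma~\ref{lem:expand} adapts them to many chains placed in the interior of a point set. Interpolation is a standard tool in counting reductions~\cite{Val79,Vad}, and Arenas, Schild, and Subercaseaux~\cite{AreSchSub} have recently taken gadget sizes to infinite and negative limits in problems whose normalized counts are rational functions. Our counts are not rational functions, and most of our work goes into extrapolating them.

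\section{Preliminaries}

\subsection{Point sets and polygons}

All of our point sets are in \emph{general position}: no three points are collinear. A \emph{triangulation} of a point set $S$ is a maximal set of non-crossing segments between points of $S$. Every non-crossing set of segments extends to one. Polygons may have holes. Two vertices of a polygon $P$ \emph{see} each other if the segment between them lies in the closed region bounded by $P$, and a triangulation of $P$ is a maximal non-crossing set of such segments. We write $\tr(S)$ and $\tr(P)$ for the numbers of triangulations, and use the bound $\tr(S)\le 30^{|S|}$ of~\cite{ShaShe}. The $k$th Catalan number is $\Cat_k=\binom{2k}{k}/(k+1)$.

Each of our constructions has a bounded number of rounds. A round places polynomially many points, either by a formula with a small parameter, or in open regions of inverse-polynomial size while avoiding polynomially many lines. The requirements on the small parameters are sign conditions on polynomials of bounded degree in those parameters and the earlier coordinates. So ``sufficiently small'' can always be read as ``inverse-polynomially small'', and scaling after each round keeps all coordinates integers of polynomial magnitude. We do not repeat this argument below.

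\subsection{Counting complexity}

A counting problem is in \sharpp{} if it counts the witnesses accepted by a polynomial-time verifier. Triangulations can be verified in polynomial time, so only hardness needs proof. We reduce from the following result. For a multigraph $G$, let $G_\ell$ be the graph obtained by subdividing each edge $\ell$ times.

\begin{lemma}[Xia, Zhang, and Zhao~\cite{XiaZhaZha}]\label{lem:xzz}
It is \sharpp-complete to count the matchings, of all sizes, in a planar bipartite graph whose vertices have degree two on one side and degree three on the other. Equivalently, it is \sharpp-complete to count the matchings of $G_1$ for a 3-regular planar multigraph $G$.
\end{lemma}

The count is multiplicative over components, so we may assume that $G$ is connected.

\section{Polygons of bounded visibility}\label{sec:polygons}

The vertices of the lenses in Eppstein's polygons see many other vertices. In this section we give a different reduction that avoids this.

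Let $G$ be a connected 3-regular planar multigraph. Start from an orthogonal drawing of $G_2$ on a grid of polynomial size~\cite{Val81}. For any $\ell$ above a polynomial threshold, this gives a straight-line drawing of $G_\ell$, with subdivision points at all the bends. Push each degree-three vertex slightly along the middle one of its edges, so that all three of its angles become less than $\pi$, and then perturb all vertices into general position.

At each vertex $v$ of $G_\ell$ let $d_1,d_2,d_3$ be the vectors from $v$ to its neighbors, taking $d_3=-d_1-d_2$ if $v$ has degree two. These vectors positively span the plane. For small $\eps>0$, let $\Delta_v$ be the triangle with corners $c_j=v-\eps d_j$. It contains $v$, and the ray from $v$ in direction $d_j$ leaves it through the side opposite $c_j$. If $d_j$ comes from an edge $e$, we call this side the \emph{gate} of $e$ at $v$.

For each edge $e=uv$, the convex hull of $\Delta_u\cup\Delta_v$ is a hexagon $X_e$, which the two gates of $e$ cut into $\Delta_u$, $\Delta_v$, and a thin quadrilateral. The hexagons of two edges at $v$ meet only in $\Delta_v$, because their quadrilaterals are separated by the line through $v$ and the corner shared by their gates. Hexagons of non-adjacent edges are disjoint. Let $P_\ell$ be the polygon formed by the union of the hexagons, perturbed so that its vertices are in general position and have distinct $x$-coordinates.

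If $u$ and $v$ are distinct and non-adjacent, the segment $uv$ is not contained in the drawing, so for small $\eps$ no corner of $\Delta_u$ sees a corner of $\Delta_v$. Thus two vertices of $P_\ell$ see each other exactly when they belong to a common hexagon, and each vertex sees at most eleven others.

For a symmetric matrix $M$ with rows and columns indexed by $\{0,1\}$, define $W_G(M)$ as follows. Choose at most one half-edge at each vertex of $G$, give each edge the weight $M_{xy}$, where $x$ and $y$ indicate whether its two halves are chosen, and sum the product of these weights over all choices. Let
\[
E=\begin{pmatrix}2&3\\3&6\end{pmatrix},\qquad B=\begin{pmatrix}1&1\\1&0\end{pmatrix}.
\]

\begin{lemma}\label{lem:polygon-count}
$\tr(P_\ell)=W_G\bigl(E(BE)^\ell\bigr)$.
\end{lemma}

\begin{proof}
Call a gate \emph{open} in a triangulation if it is not an edge of the triangulation. An open gate of $e$ at $v$ is crossed by some edge. That edge lies in $X_e$, so it starts at the opposite corner of $\Delta_v$. Two such edges through different sides of $\Delta_v$ would cross, so at most one gate is open at each vertex.

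Fix any set of open gates with this property. The other gates cut $P_\ell$ into triangles and one convex polygon for each edge $e$, which must be triangulated without using the open gates of $e$. With zero, one, or two open gates, this can be done in $2$, $5-2=3$, or $14-2\cdot5+2=6$ ways. These are the entries of $E$. The matrix $B$ expresses the condition at a vertex of degree two, and summing along each subdivided edge gives the formula.
\end{proof}

\begin{lemma}\label{lem:polygon-hard}
It is \sharpp-hard to count the triangulations of a polygon whose vertices are in general position, have distinct $x$-coordinates, have integer coordinates of polynomial magnitude, and each see at most eleven others.
\end{lemma}

\begin{proof}
Let $\mu_G(\lambda)$ be the polynomial whose coefficient of $\lambda^j$ counts the $j$-edge matchings of $G$. If $M=\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$ with $a>0$ and $b\ge0$, then $M_{xy}=a(b/a)^{x+y}+xy\,(\det M)/a$. Expand the product over the edges. The edges that take the second term must form a matching, and each unmatched vertex contributes $1+3b/a$. Therefore
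\[
W_G(M)=a^{|E(G)|}\Bigl(1+\frac{3b}{a}\Bigr)^{|V(G)|}\,\mu_G\Bigl(\frac{\det M}{(a+3b)^2}\Bigr).
\]
Multiplying $M$ on the right by $BE=\left(\begin{smallmatrix}5&9\\2&3\end{smallmatrix}\right)$ multiplies its determinant by $-3$, and replaces $a+3b$ by $32a+11b\ge3(a+3b)$. So by Lemma~\ref{lem:polygon-count}, the numbers $\tr(P_\ell)$ for successive $\ell$ give the values of $\mu_G$ at points of strictly decreasing absolute value. From $|V(G)|+1$ of them we can interpolate $\mu_G$. The number of matchings of $G_1$ is $W_G(B)=4^{|V(G)|}\mu_G(-1/16)$, and the result follows from Lemma~\ref{lem:xzz}.
\end{proof}

\section{Reduction to point sets}

\subsection{From points to chains}

\begin{definition}
To \emph{mark} a point $v$ of $S$, interior to the convex hull of $S$, we choose a line through $v$ that contains no other point of $S$, and call its two open half-planes the \emph{outer side} and the \emph{inner side} of $v$. Two marked points \emph{face} each other if each lies in the outer side of the other. To \emph{expand} $v$ to order $k\ge1$, we replace it by the unmarked points
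\[
p_j=v+\eps j\,d-\eps^2j^2\,d^\perp\qquad(0\le j\le k),
\]
where $d$ is parallel to the marking line, $d^\perp$ is a normal pointing into the outer side, and $\eps>0$ is sufficiently small.
\end{definition}

The points $p_j$ form a convex chain whose chords lie on its inner side. For small $\eps$ it has the following properties:
\begin{description}
\item[E1.] Each $p_j$ is on the same side as $v$ of every line through two other points of $S$, and of every other marking line.
\item[E2.] The line through any two of the $p_j$ splits $S\setminus\{v\}$ as the marking line does.
\end{description}
Several points can be expanded in a single round, with the same small $\eps$. Every triple then has the orientation that it would get from expanding them one at a time.

Give each side $\sigma$ of each marked point a variable $z_\sigma$. For an edge $uv$, let $z_{v,u}$ be the variable of the side of $v$ that contains $u$, or $0$ if $v$ is unmarked. For a triangulation $T$, define
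\[
R_T=\prod_{uv\in T}\frac1{1-z_{u,v}-z_{v,u}}.
\]
Let $g(w)=\sum_{j\ge1}\Cat_{j-1}w^j=(1-\sqrt{1-4w})/2$, the inverse of $w=z(1-z)$. For a power series $f(z)$, define
\begin{align*}
\Out_kf&=[z^k]f(z)=\frac1{2\pi\ii}\oint\frac{f(z)\,dz}{z^{k+1}},\\
\In_kf&=[w^k]f(g(w))=\frac1{2\pi\ii}\oint\frac{f(z)(1-2z)\,dz}{(z(1-z))^{k+1}},
\end{align*}
where the integrals are over a small circle around $0$.

\begin{lemma}\label{lem:expand}
Let $S'$ be obtained from $S$ by expanding $v$ to order $k$. Identifying all of the $p_j$ with $v$ maps each triangulation $T'$ of $S'$ to a triangulation $T$ of $S$, its \emph{contraction}. For every $T$,
\[
\sum_{T'\mapsto T}R_{T'}=\Out_k\In_kR_T,
\]
where $\Out_k$ acts on the outer variable of $v$ and $\In_k$ on its inner variable.
\end{lemma}

\begin{proof}
Let $\eps$ decrease to zero. No orientation changes, so $T'$ remains a triangulation. In the limit, the triangles with two or more chain vertices collapse. By E1 the others tend to non-degenerate triangles, which have disjoint interiors and cover the convex hull. They form a triangulation $T$.

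Conversely, fix $T$. Any $T'\mapsto T$ contains the triangles of $T$ that avoid $v$, and fills the star of $v$ with triangles that each have a chain vertex. It contains each edge $p_jp_{j+1}$, because by E1, E2, and convexity no segment crosses such an edge. The marking line passes through two triangles of $T$ at $v$. In $T'$ these must have $p_0$ and $p_k$ in place of $v$, since otherwise they would contain these points. What remains is one polygon on each side of the chain, and the two are triangulated independently.

Consider one side, and let $q_1,\dots,q_s$ be the neighbors of $v$ on this side in angular order; $s\ge1$ because $v$ is interior. The chords of the chain that belong to $T'$ leave exposed a path from $p_0$ to $p_k$, with $j$ edges, say. On the outer side there are no chords, and $j=k$. On the inner side, an exposed edge spanning $l$ chain edges cuts off a convex polygon with $\Cat_{l-1}$ triangulations, so there are $[w^k]g(w)^j$ choices that leave $j$ edges. The exposed edges then form triangles with $q_1,\dots,q_s$ in order, with $q_l$ taking $x_l\ge0$ of them and $\sum x_l=j$. Every such choice gives a triangulation, as all its triangles are correctly oriented by E1 and E2.

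The point $q_l$ has $x_l+1$ edges to the chain. Writing $y_l=z_{q_l,v}$, the total weight of these choices is
\[
\sum_{x_1+\dots+x_s=j}\ \prod_l\frac1{(1-y_l)^{x_l+1}}=[z^j]\prod_l\frac1{1-y_l-z}.
\]
The last product is the part of $R_T$ that involves the variable of this side. Summing over the exposed paths applies $\Out_k$ or $\In_k$ to it.
\end{proof}

When all marked points are expanded to order $K$, let $N_T(K)$ be the number of triangulations that contract to $T$. By Lemma~\ref{lem:expand}, it is obtained by applying $\Out_K$ to every outer variable of $R_T$ and $\In_K$ to every inner variable.

\begin{corollary}\label{cor:lower}
If $T$ contains a perfect matching of the $2m$ marked points in which matched points face each other, then $N_T(K)\ge\bigl(64^K/O(K^{7/2})\bigr)^m$.
\end{corollary}

\begin{proof}
Every inner side has an edge. So, coefficient by coefficient, $R_T$ is at least the product of a factor $1/(1-z_\sigma-z_\tau)$ for each matched pair of outer sides and a factor $1/(1-z_\sigma)$ for each inner side. These contribute $\binom{2K}{K}$ and $\Cat_K$, respectively.
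\end{proof}

\subsection{Walls}

\begin{definition}
A set of \emph{walls} is a set of disjoint segments with marked endpoints, such that two endpoints face each other if and only if they belong to the same wall.
\end{definition}

Any vertical segments with distinct $x$-coordinates can be made into walls. Give each endpoint a vertical marking line with its outer side on the left, and tilt this line very slightly so that the outer side includes the other endpoint. Of two different walls, the one on the right then lies in the inner sides of the one on the left.

Throughout this subsection, $S$ has $n$ points, and its marked points are the endpoints of $m\ge1$ walls. For a triangulation $T$, let $\Gamma=\Gamma(T)$ be its subgraph induced on the wall endpoints. Let $r_\sigma$ count the edges of $T$ from side $\sigma$ to unmarked points, and let
\[
U_T=\prod_\sigma(1-z_\sigma)^{-r_\sigma}.
\]
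Thus $R_T$ is $U_T$ times a factor that depends only on $\Gamma$. When $1/h$ is an integer greater than one, put
\[
K=h^{-2}-1,\qquad \nu_T(h)=64^{-Km}N_T(K).
\]
We need an asymptotic expansion of $\nu_T(h)$ whose error bound is uniform in the number of terms.

\begin{lemma}\label{lem:asymptotic}
There are an absolute integer constant $C$ and real numbers $\omega_i(T)$ such that, for all $D\ge1$ and $h\le1/(CD)$,
\[
\Bigl|\nu_T(h)-\sum_{i<D}\omega_i(T)h^i\Bigr|\le C^n(CDh)^D.
\]
If $T$ omits a wall, then $\omega_i(T)=0$ for all $i$. Otherwise $\omega_i(T)=\Lambda_{i,\Gamma}(U_T)$, where $\Lambda_{i,\Gamma}$ is a linear functional, determined by $i$, the walls, and $\Gamma$, that depends only on the Taylor expansion of its argument to order $i$ at the point $(\frac12,\dots,\frac12)$.
\end{lemma}

\begin{proof}
The function $R_T$ is analytic and bounded where all variables have real part at most $(1-h)/2$. So we may open the circles defining $\Out_K$ and $\In_K$ into vertical lines. Substituting $z=(1-h\zeta)/2$ gives
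\[
\Out_Kf=\frac{2^Kh}{2\pi\ii}\int(1-h\zeta)^{-1/h^2}f\,d\zeta,\qquad
\In_Kf=\frac{2\cdot4^Kh^2}{2\pi\ii}\int\zeta\,(1-h^2\zeta^2)^{-1/h^2}f\,d\zeta.
\]
We integrate upward, along $\Re\zeta=1$ for outer sides and $\Re\zeta=3$ for inner sides. Each edge of $\Gamma$ contributes $2/(h(\zeta_\sigma+\zeta_\tau))$ to $R_T$, and $U_T$ becomes $\prod_\sigma(2/(1+h\zeta_\sigma))^{r_\sigma}$. If $\Gamma$ has $e$ edges, the constants and powers of $h$ in $\nu_T(h)$ combine to $4^m2^eh^{6m-e}(2\pi\ii)^{-4m}$. By planarity, $e\le6m$.

Let $\gamma(t)=(1+h^2t^2/2)^{-1/(2h^2)}$. For $\zeta=c+\ii t$ with $|c|\le3$, and $h\le1/10$, we have
\begin{equation}\label{eq:decay}
|1-h\zeta|^{-1/h^2}\le(1-hc)^{-1/h^2}\gamma(t),\qquad |1-h^2\zeta^2|^{-1/h^2}=O(\gamma(t)).
\end{equation}
Also $\gamma(t)\ge e^{-t^2/4}$, and $\gamma(t)$ increases with $h$. If $j\ge1$ and $h^2\le1/(2j+4)$, then $\gamma(t)\le(1+t^2/(4j+8))^{-j-2}$, and rescaling $t$ gives
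\begin{equation}\label{eq:moments}
\int_{-\infty}^\infty(3+|t|)^j\gamma(t)\,dt\le O(j)^{(j+1)/2}.
\end{equation}

\emph{Moving the contours.} For each wall, with outer sides $\alpha$ and $\beta$, move the contour of $\zeta_\alpha$ to $\Re\zeta_\alpha=-2$. By the definition of walls, the only outer side that can share an edge with $\alpha$ is $\beta$. The poles that come from inner sides have real part $-3$. So we cross just one pole, at $\zeta_\alpha=-\zeta_\beta$, if the wall is in $T$, and none otherwise. The integral splits into at most $2^m$ terms, in each of which every wall takes either the residue or the moved contour.

In all of these terms, the remaining denominators $\zeta_\sigma+\zeta_\tau$ have modulus at least one, and $U_T=2^{O(n)}$. A wall that takes the residue contributes $(1-h^2\zeta_\beta^2)^{-1/h^2}$. By~\eqref{eq:decay}, a wall that takes the moved contour contributes at most
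\[
\bigl((1+2h)(1-h)\bigr)^{-1/h^2}\gamma(\Im\zeta_\alpha)\gamma(\Im\zeta_\beta)=O(e^{-1/h})\,\gamma(\Im\zeta_\alpha)\gamma(\Im\zeta_\beta).
\]
By~\eqref{eq:moments}, the terms with a moved contour therefore total at most $2^{O(n)}e^{-1/h}\le2^{O(n)}(Dh)^D$. If $T$ omits a wall, there are no other terms, and we are done.

\emph{The main term.} Otherwise one term remains, with $\zeta_\alpha=-\zeta_\beta$ for every wall. It has the form $\int\Phi(\zeta)\Psi(h,\zeta)\,d\zeta$, over the $3m$ remaining variables, where
\[
\Psi(h,\zeta)=h^{6m-e}\,U_T\prod_{\sigma\text{ remaining}}(1-h^2\zeta_\sigma^2)^{-1/h^2}.
\]
The factor $\Phi$ depends on neither $h$ nor $U_T$, and $|\Phi|\le2^{O(n)}\prod_{\sigma\text{ inner}}|\zeta_\sigma|$. Let $\Psi_i(\zeta)$ be the coefficient of $h^i$ in $\Psi$, and define $\omega_i(T)=\int\Phi\Psi_i\,d\zeta$. This is real by symmetry under conjugation. Since $z_\sigma-\frac12=-h\zeta_\sigma/2$, it depends on $U_T$ in the way claimed.

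To bound the error, fix $\zeta$, and let $\theta=\max_\sigma|\zeta_\sigma|\ge3$ and $\rho=1/(10\theta^2)$. For complex $|\eta|\le\rho$, the function $(1-\eta^2\zeta_\sigma^2)^{-1/\eta^2}=\exp(\zeta_\sigma^2+O(1))$ is analytic in $\eta$, and $|1+\eta\zeta_\sigma|\ge\frac12$. Hence
\[
|\Psi(\eta,\zeta)|\le H:=2^{O(n)}\prod_{\sigma\text{ remaining}}\gamma(\Im\zeta_\sigma)
\]
on this disk, and $|\Psi_i|\le H\rho^{-i}$ by Cauchy's estimate. By~\eqref{eq:decay} we may also take $|\Psi(h,\zeta)|\le H$. It follows that
\[
\Bigl|\Psi(h,\zeta)-\sum_{i<D}\Psi_i(\zeta)h^i\Bigr|\le3H(2h/\rho)^D=3H(20h)^D\theta^{2D}:
\]
sum the tail of the series if $h\le\rho/2$, and bound each term on the left separately if not. Finally, use $\theta^{2D}\le\sum_\sigma|\zeta_\sigma|^{2D}$ and integrate against $|\Phi|$. By~\eqref{eq:moments} with $j\le2D+1$, the result is at most $2^{O(n)}O(Dh)^D$.
\end{proof}

For a set $F$ of segments between unmarked points of $S$, define
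\[
A_i(S,F)=\sum_{T\supseteq F}\omega_i(T).
\]
Only triangulations that contain every wall contribute to this sum.

\begin{lemma}\label{lem:extrapolate}
With an oracle for counting point set triangulations, $A_i(S,\emptyset)$ can be computed to within $2^{-b}$ in time polynomial in $n$, $i$, and $b$.
\end{lemma}

\begin{proof}
One oracle call, with the wall endpoints expanded to order $K$, gives $\sum_T\nu_T(h)$. Choose $D>i$, let $M=4CD^3$, and make this call for $h=1/(jM)$, $j=1,\dots,D$. Interpolate a polynomial of degree less than $D$ through the results, and return its coefficient of $h^i$.

By Lemma~\ref{lem:asymptotic}, each result is within $(30C)^n(CD/M)^D$ of $\sum_{l<D}A_l(S,\emptyset)h^l$. The Lagrange basis polynomials are $\prod_{l\ne j}(Mh-1/l)/(1/j-1/l)$, and the absolute values of their coefficients of $h^i$ sum to at most $M^i(2D^2)^D$. So the error is at most $(30C)^nM^i2^{-D}$, which is below $2^{-b}$ for some polynomially bounded $D$.
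\end{proof}

\subsection{Probes}

We next show how to force edges. The size $k$ of a probe will enter the count through polynomials in $k$, $2^k$, and $\Cat_k$, so we first show that such polynomials can be interpolated.

\begin{lemma}\label{lem:independent}
For each $q\ge2$ there is an $L=q^{O(1)}$ such that no nonzero real polynomial $Q$, of degree at most $q$ in each of three variables, has $Q(k,2^k,\Cat_k)=0$ for all $k=1,\dots,L$.
\end{lemma}

\begin{proof}
Write $Q(k,2^k,\Cat_k)=\sum_{t=1}^Np_t(k)H_t(k)$, where the $p_t$ are nonzero polynomials, the $H_t$ are distinct monomials in $2^k$ and $\Cat_k$, and $N\le(q+1)^2$. For $H(k)=2^{ak}\Cat_k^{\,b}$ with integers $a$ and $b$,
\[
\frac{H(k+1)}{H(k)}=2^a\Bigl(\frac{4k+2}{k+2}\Bigr)^b.
\]
If $H$ agrees with a rational function for large $k$, this ratio has as many zeros as poles in $\frac12+\mathbb Z$, and it tends to one, so $b=a=0$. Thus no quotient of two of the $H_t$ is rational. The standard argument for hypergeometric terms~\cite{PetWilZei} now shows that no nontrivial relation $\sum r_t(k)H_t(k)=0$ with rational functions $r_t$ holds for all large $k$: dividing a shortest such relation by its first term and taking differences would give a shorter one.

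Let $M(k)$ be the $N\times N$ matrix with entries $p_t(k+j)H_t(k+j)/H_t(k)$, for $0\le j<N$. Its determinant is a rational function of degree $q^{O(1)}$ with no poles at positive integers. If it were identically zero, a dependence among the rows would give a linear recurrence of order less than $N$, with polynomial coefficients, satisfied by all $N$ sequences $p_tH_t$. These sequences would then be linearly dependent for large $k$, which we have excluded. So the determinant has $q^{O(1)}$ zeros. But whenever $Q$ vanishes at $k,\dots,k+N-1$, the nonzero vector $(H_t(k))_t$ lies in the kernel of $M(k)$.
\end{proof}

Consider the ring of real polynomials in $k$, $2^k$, $\Cat_k$, and $1/(k+2),1/(k+3),\dots$, viewed as functions of $k\ge1$. By Lemma~\ref{lem:independent}, the substitution
\[
k\mapsto-1,\qquad2^k\mapsto\tfrac12,\qquad\Cat_k\mapsto-\tfrac12
\]
is a well-defined homomorphism $\varphi$ from this ring to the reals. It gives a meaning to a chain of $-1$ edges.

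\begin{lemma}\label{lem:minus-one}
Let $f(z)=(1-z)^{-r}(1-2z)^{-j}$, with $r,j\ge0$ and $1\le r+j\le s$. Then $\Out_kf$ and $(k+2)\cdots(k+s)\In_kf$ are polynomials of degree $O(s)$ in $k$, $2^k$, and $\Cat_k$. Moreover,
\[
\varphi(\Out_kf)=-\lim_{z\to\infty}zf(z),\qquad\text{and}\qquad
\varphi(\In_kf)=\lim_{z\to\infty}z^2f(z)\quad\text{if }r+j\ge2.
\]
\end{lemma}

\begin{proof}
Write $f=\sum_{a\ge1}\alpha_a(1-z)^{-a}+\sum_{a\ge1}\beta_a(1-2z)^{-a}$ in partial fractions. We have
\[
\Out_k(1-z)^{-a}=\binom{k+a-1}{a-1},\qquad\Out_k(1-2z)^{-a}=2^k\binom{k+a-1}{a-1}.
\]
The binomial coefficient vanishes at $k=-1$ unless $a=1$. So $\varphi(\Out_kf)=\alpha_1+\beta_1/2=-\lim zf(z)$.

Since $1/(1-g(w))$ is the Catalan generating function and $1-2g(w)=\sqrt{1-4w}$, we also have
\begin{align*}
\In_k(1-z)^{-a}&=\frac a{2k+a}\binom{2k+a}{k}=a\Cat_k\prod_{l=1}^{a-1}\frac{2k+l}{k+l+1},\\
\In_k(1-2z)^{-2c}&=4^k\binom{k+c-1}{c-1},\\
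\In_k(1-2z)^{-2c-1}&=(k+1)\Cat_k\prod_{l=1}^{c}\frac{2k+2l-1}{2l-1}.
\end{align*}
Applying $\varphi$ gives $\varphi(\In_kf)=-\alpha_1/2+\alpha_2+\beta_2/4$. If $r+j\ge2$, then $\beta_1=-2\alpha_1$, and so this equals $-\alpha_1+\alpha_2-\beta_1/4+\beta_2/4=\lim z^2f(z)$.
\end{proof}

\begin{definition}
A set of directed segments between unmarked points of $S$ is \emph{separated} if none of them crosses a wall, their tails are distinct points interior to the convex hull of $S$, and the segment between any two tails crosses a wall.
\end{definition}

Let $F'$ be separated. For each segment of $F'$, with tail $v$ and head $u$, choose affine coordinates in which $v=(0,0)$ and $u=(1,0)$, and add the \emph{probe} $x=(\eps,\eps^2)$. Mark it by the line through $x$ and $(\frac12,0)$, with the outer side below. No head is also a tail, so for small $\eps$ the enlarged set is in general position and its markings are valid. The segment between any two probes crosses a wall.

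\begin{lemma}\label{lem:probe}
A triangulation of $S$ contains $uv$ if and only if its triangle containing $x$ has exactly one vertex in the outer side of $x$.
\end{lemma}

\begin{proof}
Because $x$ is so close to $v$, this triangle consists of $v$, a vertex $q$ below line $vx$, and a vertex $q'$ above it. For small $\eps$, each point of $S\setminus\{u,v\}$ is either below all three of line $uv$, line $vx$, and the marking line, or above all three. So $v$ is in the outer side, $q'$ is in the inner side, and $q$ is in the inner side exactly when $q=u$. No point lies strictly between the rays $vu$ and $vx$, so $q=u$ exactly when $uv$ is an edge.
\end{proof}

Let $S_k$ be obtained from $S$ by adding the probes for $F'$ and expanding each of them to order $k$. The wall endpoints remain marked and unexpanded.

\begin{lemma}\label{lem:force}
Let $F'$ be separated. In time polynomial in $n$ and $i$, we can compute an integer $L$ and rational numbers $c_1,\dots,c_L$ such that, for every set $F$ of segments between unmarked points of $S$,
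\[
A_i(S,F\cup F')=\sum_{k=1}^Lc_k\,A_i(S_k,F).
\]
\end{lemma}

\begin{proof}
Let $T$ range over the triangulations of $S$ together with the unexpanded probes that contain $F$ and all the walls. No two probes are adjacent in $T$. For a probe $x$, let $f_x^+(z)$ and $f_x^-(z)$ be the products of $1/(1-z-z_{q,x})$ over its neighbors $q$ in its outer and inner side, respectively. Let $V_T$ be the product of $1/(1-z_\sigma)$ over the edges from wall endpoints to unmarked points of $S$. Expansion of the probes does not change $\Gamma$, so Lemmas~\ref{lem:expand} and~\ref{lem:asymptotic} give
\begin{equation}\label{eq:probes}
A_i(S_k,F)=\sum_T\Lambda_{i,\Gamma(T)}\Bigl(V_T\prod_x(\Out_kf_x^+)(\In_kf_x^-)\Bigr).
\end{equation}
Each $z_{q,x}$ is zero or a variable of a wall. Expand $f_x^\pm$ to order $i$ in the differences $z_\sigma-\frac12$. If the side in question has $s$ neighbors, the coefficient of a monomial of degree $l$ is a constant multiple of $(1-z)^{-r}(1-2z)^{-j}$ with $r+j=s+l\le n+i$.

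By Lemma~\ref{lem:minus-one}, multiplying~\eqref{eq:probes} by $((k+2)\cdots(k+n+i))^{|F'|}$ therefore gives a polynomial in $k$, $2^k$, and $\Cat_k$ of polynomially bounded degree. By Lemma~\ref{lem:independent}, its coefficients are determined by its values at $k=1,\dots,L$, through a linear system of polynomial size with integer entries of polynomial length. Solving this system expresses $\varphi(A_i(S_k,F))$ as a rational combination $\sum c_kA_i(S_k,F)$.

It remains to evaluate $\varphi$ on~\eqref{eq:probes}, which we do one Taylor coefficient at a time. The constant coefficient of $f_x^\pm$ is asymptotic to $(-z)^{-s}$ as $z\to\infty$, and all other coefficients decay faster. By Lemma~\ref{lem:minus-one}, $\varphi(\Out_kf_x^+)$ is the constant $1$ if $x$ has one outer neighbor, and $0$ otherwise. In the first case $x$ has at least two inner neighbors, and $\varphi(\In_kf_x^-)$ is the constant $1$ if it has exactly two, and $0$ otherwise.

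So the surviving triangulations $T$ are those in which every probe has one outer and two inner neighbors. Deleting the probes from such a $T$ leaves a triangulation $T_0$ of $S$, and $T$ contributes $\Lambda_{i,\Gamma}(V_T)=\omega_i(T_0)$. By Lemma~\ref{lem:probe}, $T_0$ contains $F\cup F'$ and the walls. Conversely, in any such $T_0$ the probes lie in different triangles, because walls separate them. Joining each probe to the corners of its triangle gives the unique surviving $T$ that yields $T_0$. The total is $A_i(S,F\cup F')$.
\end{proof}

\subsection{Completing the reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P$ be a polygon as in Lemma~\ref{lem:polygon-hard}. We may assume that it is not convex. Form $S$ from the vertices of $P$, three points whose triangle encloses $P$, and a set of walls, as follows. For each two vertices that do not see each other, the segment between them has a part outside $P$. Add a short vertical wall that crosses this part and is disjoint from the closed region of $P$. Choose these $m$ walls to have distinct $x$-coordinates and to keep $S$ in general position, and let $n=|S|$.

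Let $F$ be any set of segments between mutually visible vertices of $P$, directed arbitrarily. For each segment, at most $131$ others have a tail that equals or sees its tail. So a greedy coloring partitions $F$ into at most $132$ separated sets, which remain separated when more points are added. Apply Lemma~\ref{lem:force} once for each of these sets. There are boundedly many applications, so this expresses $A_i(S,F)$ as a linear combination, with rational coefficients of polynomial length, of polynomially many values $A_i(S',\emptyset)$ for sets $S'$ of polynomial size. By Lemma~\ref{lem:extrapolate}, we can therefore compute $A_i(S,F)$ to within $2^{-b}$ in time polynomial in $n$, $i$, and $b$.

We do this for the boundary $\partial P$, and for the edge set $T^*\supseteq\partial P$ of one triangulation of $P$. Let $Z_i=A_i(S,T^*)$. A triangulation of $S$ containing $\partial P$ consists of independently chosen triangulations of the inside and the outside of $P$. Its weight $\omega_i$ depends only on the edges at wall endpoints, all of which are outside. Hence
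\begin{equation}\label{eq:ratio}
A_i(S,\partial P)=\tr(P)\,Z_i\qquad\text{for every }i.
\end{equation}

We claim that some $Z_i$ with $i\le7m$ is large enough to divide by. Some triangulation contains both $T^*$ and all the walls, so by Corollary~\ref{cor:lower},
\[
\sum_{T\supseteq T^*}\nu_T(h)\ge2^{-O(m)}h^{7m}.
\]
By Lemma~\ref{lem:asymptotic} with $D=7m+1$, this sum differs from $\sum_{i\le7m}Z_ih^i$ by at most $2^{O(n\log n)}h^{7m+1}$. For a suitable $h=2^{-O(n\log n)}$, used only in this argument, the difference is less than half the lower bound. Therefore $\max_{i\le7m}|Z_i|\ge2^{-O(n^2\log n)}$.

Now compute $Z_i$ and $A_i(S,\partial P)$ for all $i\le7m$, with $b$ a sufficiently large multiple of $n^3$, and select the $i$ for which the computed $|Z_i|$ is largest. By~\eqref{eq:ratio} and the bound $\tr(P)\le30^n$, the ratio of the two computed values rounds to $\tr(P)$. The theorem follows from Lemma~\ref{lem:polygon-hard}.
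\end{proof}

\section{Approximate counting}

Extrapolation amplifies errors, so the reduction above says nothing about approximation. For that we use no probes. Instead we show that almost all triangulations of an expanded point set pair up its outer sides, if this can be done at all.

\subsection{Non-crossing matchings}

Call a straight-line drawing of a bipartite graph \emph{rightward} if it has equally many red and blue vertices, in general position and with distinct $x$-coordinates, and every edge has a red left endpoint and a blue right endpoint. Finding a non-crossing perfect matching in a drawn graph is known to be hard~\cite{JanWoe}. We need this for rightward drawings.

\begin{lemma}\label{lem:matching-hard}
It is \NP-hard to decide whether a rightward drawing has a non-crossing perfect matching.
\end{lemma}

\begin{proof}
We reduce from 3-coloring a planar graph $G$, which is \NP-hard~\cite{GarJohSto}. Draw $G$ with straight edges on a polynomial grid~\cite{FraPacPol}. Put a small disk around each vertex $u$, and two points $s_u$ and $t_u$ in the disk, between two consecutive edges. For each color $c$, draw a simple polygonal path $\pi_{u,c}$ from $s_u$ to $t_u$ that circles $u$ inside the disk and that, as it passes each edge $uv$, makes a thin detour along that edge to its midpoint and back. The detours along $uv$ run in three parallel lanes, one for each color, and the two detours in each lane overlap at their tips so that they cross. Thus, for $u\ne v$, the paths $\pi_{u,c}$ and $\pi_{v,c'}$ cross exactly when $uv$ is an edge and $c=c'$. Paths of the same vertex may cross each other.

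Draw the three paths of $u$ to leave $s_u$ in nearly the same direction, and likewise to enter $t_u$. Rotate a tiny neighborhood of each crossing, and of each $s_u$ and $t_u$, so that all the paths in it head to the right, and reconnect them to the rest of the drawing with $O(1)$ segments and no new crossings. Perturb so that no segment is vertical. Wherever two consecutive segments of a path head in the same horizontal direction, insert between them a tiny segment heading the other way, forming a Z-shaped kink. Now each path alternates between steps to the right and to the left, begins and ends with a step to the right, and is crossed only in steps to the right. Coloring the vertices of each path alternately red and blue, starting with red at $s_u$, and perturbing once more gives a rightward drawing.

A perfect matching covers $s_u$ along one of its three paths. It must then use all the rightward steps of that path and all the leftward steps of the other two. So perfect matchings correspond to assignments of colors to the vertices of $G$, and the non-crossing ones correspond to proper colorings.
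\end{proof}

\subsection{From matchings to triangulations}

Let $H$ be a rightward drawing. For each red vertex and blue vertex that are not adjacent, add a short vertical wall that crosses the segment between them and no edge of $H$. Mark each blue vertex with its outer side on the left, and each red vertex with its outer side on the right, using nearly vertical lines. Let $n_0$ be the number of marked points. The only pairs that face each other are the two ends of a wall, and pairs consisting of a red point and a non-red point to its right.

Choose three angles $\theta_1\ll\theta_2\ll\theta_3$, all small enough not to disturb these relations. Tilt the marking lines of the walls by at most $\theta_1$, keep those of the blue points vertical, and tilt those of the red points clockwise by $\theta_3$. Then the direction at angle $\theta_2$ clockwise from straight up points into every inner side. Place $p$ translated copies of the construction far apart along this direction, so that points of different copies never face each other. Perturb them into general position and enclose them in a triangle of three unmarked points. Call the result $S$.

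\begin{lemma}\label{lem:deficient}
There is an absolute constant $c>0$ such that the following holds with $\delta=c/n_0$. If a triangulation $T$ of $S$ contains a perfect matching of none of the $p$ copies of $H$, then
\[
N_T(K)\le8^{Kpn_0}\,\delta^{-6|S|}\,e^{-\delta Kp}.
\]
\end{lemma}

\begin{proof}
Consider the graph formed by the edges of $T$ whose endpoints face each other. In each copy, this graph has an independent set $I$ whose set $J$ of neighbors has $|J|<|I|$. Indeed, if $T$ omits a wall of the copy, let $I$ consist of one endpoint of that wall and all the blue points; then $J$ contains only red points. Otherwise, every red--blue edge of $T$ in the copy is an edge of $H$, and Hall's theorem gives such a set of blue points.

Set $z_\sigma=\frac12+\delta$ for the outer sides of the points in the sets $I$. Set $z_\sigma=\frac12-\delta-\delta^2$ for the outer sides of the points in the sets $J$ and for all inner sides, and $z_\sigma=\frac12-\delta^2$ for the remaining outer sides. Every denominator of $R_T$ is then at least $\delta^2$, so its power series converges at this point, to a value of at most $\delta^{-6|S|}$.

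For a series $f$ with nonnegative coefficients, $\Out_Kf\le z^{-K}f(z)$ for $z>0$. Similarly $\In_Kf\le(z(1-z))^{-K}f(z)$ for $0<z\le\frac12$, since then $g(z(1-z))=z$. Therefore
\[
N_T(K)\le8^{Kpn_0}\,\delta^{-6|S|}\prod_{\sigma\text{ outer}}(2z_\sigma)^{-K}\prod_{\sigma\text{ inner}}\bigl(4z_\sigma(1-z_\sigma)\bigr)^{-K}.
\]
The logarithm of the contribution of one copy to these products is $K\bigl(-2\delta(|I|-|J|)+O(n_0\delta^2)\bigr)$, which is at most $-\delta K$ if $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Given $H$, expand every marked point of $S$ to order $K=n_0^3$. We may assume that $n_0$ is large, and that $\eps<1$.

If $H$ has a non-crossing perfect matching, then some triangulation of $S$ contains it, and all the walls, in every copy. By Corollary~\ref{cor:lower}, the expanded set has at least $8^{Kpn_0}n_0^{-O(pn_0)}$ triangulations. If not, then Lemma~\ref{lem:deficient} applies to all of the at most $30^{|S|}$ triangulations of $S$, and the expanded set has at most $8^{Kpn_0}n_0^{O(pn_0)}e^{-cn_0^2p}$ triangulations. For large $n_0$, the first of these computable bounds exceeds the second by a factor greater than $4^p$.

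The expanded set has $n\le2pn_0^4$ points. Taking $p=\lceil(2n_0^4)^{1/\eps}\rceil$ makes $n$ polynomial in $n_0$ and gives $n^{1-\eps}\le p^{(1+\eps)(1-\eps)}\le p$. So an approximation within a factor of $2^{n^{1-\eps}}$ distinguishes the two cases, which is \NP-hard by Lemma~\ref{lem:matching-hard}.
\end{proof}

A \emph{flip} changes a triangulation by replacing a single edge. Random flips mix in polynomial time for points in convex position~\cite{McSTet,EppFri}, while exponential lower bounds are known for lattice triangulations under non-uniform weights~\cite{CapMarSinSta}. Our construction gives such a bound for the uniform distribution.

\begin{corollary}\label{cor:flip}
For infinitely many $n$ there is a set of $n$ points in general position on which every Markov chain that moves by flips and has the uniform stationary distribution has mixing time $2^{\Omega(n)}$.
\end{corollary}

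\begin{proof}
Apply the construction of Lemma~\ref{lem:matching-hard} to a single edge, with two colors in place of three. The resulting $H$ has exactly two non-crossing perfect matchings, $M_1$ and $M_2$, and each has at least two edges crossed by the other. Take $p=1$ and let $K$ grow, so that $n=\Theta(K)$.

Let $\mathcal A_j$ be the set of triangulations whose contraction contains $M_j$. By Corollary~\ref{cor:lower}, each $\mathcal A_j$ has at least $8^{Kn_0}K^{-O(1)}$ members. By Lemma~\ref{lem:deficient}, only $O(8^{Kn_0}e^{-\delta K})$ triangulations lie in neither. A flip removes at most one edge from the contraction, so no flip connects $\mathcal A_1$ to $\mathcal A_2$. Thus, in the stationary distribution conditioned on the smaller of these two disjoint sets, the probability of leaving that set in one step is $2^{-\Omega(n)}$. The mixing time is at least a constant times the reciprocal of this probability~\cite{LevPer}.
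\end{proof}

\section{Conclusions and open problems}

Counting the triangulations of a point set is \sharpp-complete, and even very rough approximation is \NP-hard. Our exact reduction makes many oracle calls and relies on cancellation among their answers. Is there a reduction that makes only one?

The point sets in that reduction have polynomial size, but of very large degree. We therefore do not obtain a lower bound close to the $n^{O(\sqrt n)}$ running time of Marx and Miltzow. Does the exponential time hypothesis rule out time $2^{o(\sqrt n)}$? For approximation, can the factor $2^{\eps n}$ be achieved in polynomial time for each fixed $\eps>0$?

Finally, Eppstein also asked about counting the plane graphs, non-crossing matchings, spanning trees, and Hamiltonian cycles of a point set. Our proofs do not cover these, because Lemma~\ref{lem:expand} uses the fact that a triangulation contains every uncrossed segment. Can walls and probes be built for these structures too?

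\end{document}
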